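\documentclass[11pt]{article}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=blue]{hyperref}
\usepackage[titletoc]{appendix}
\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newenvironment{rmk}{\begin{remark} \rm }{\hfill $\Box$ \end{remark}}
\newenvironment{prf}{\noindent {\it Proof:} \ }{\hfill $\Box$\medskip}

\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fp{\mathfrak{p}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cU{\mathcal{U}}
\newcommand\cF{\mathcal{F}}
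\newcommand\cA{\mathcal{A}}
\newcommand\bB{\mathbf{B}}
\newcommand\Ld{\Lambda}
\newcommand\bL{\bar\Lambda}
\newcommand\al{\alpha}
\newcommand\gm{\gamma}
\newcommand\re{\operatorname{Re}}
\newcommand\Ad{\operatorname{Ad}}

\begin{document}

\title{Serre relations, random shuffles and stationary characters of affine quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the sequences of characters of the quiver Hecke algebras of an affine ADE quiver that are coherent under restriction at both ends. In type $A$ these are characters of affine Hecke algebras at a root of unity. The extreme ones are random shuffles of independent letters with countably many walks on level zero fundamental modules. The proof has two steps. First, every ergodic random word obeying the Serre relations is written as an infinite product of generalized minors on a loop group. Then the canonical basis is used to show that the parameters of this product are real. As applications, we find all local limits of large modules and attach Thoma parameters to the extreme characters of cyclotomic quotients of every level.
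\end{abstract}

\tableofcontents

\section{Introduction}

Thoma's theorem \cite{Th}, from 1964, describes the characters of the symmetric groups $S_n$ as $n\to\infty$. The extreme families of normalized characters that are coherent under restriction are indexed by two non-negative sequences of total sum at most one. An equivalent statement had been proved by Aissen, Schoenberg, Whitney and Edrei \cite{ASW, Ed}: if all the Jacobi--Trudi determinants formed from the coefficients of $P(t)=1+P_1t+\cdots$ are non-negative, then
\begin{equation}\label{edrei}
P(t)=e^{\gm t}\prod_{k}\frac{1+\beta_kt}{1-\al_kt},\qquad \al_k,\beta_k,\gm\ge0,\quad \sum_k(\al_k+\beta_k)<\infty .
\end{equation}
Vershik and Kerov identified the parameters with the lengths of rows and columns of large Young diagrams \cite{VK1}, and extended the theorem to Hecke algebras with positive parameter \cite{VK2} (see also \cite{Ne}). At roots of unity, Wenzl \cite{We} constructed traces that factor through semisimple quotients. More recently, Lecouvey and Tarrago obtained classifications of the same kind for Littelmann paths \cite{LT1} and for alcove walks \cite{LT2}.

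In all these cases the branching rule is explicit. It is not so for the affine Hecke algebra of $GL_n$ at a root of unity, whose simple characters form the dual of Lusztig's canonical basis \cite{Ar}. Moreover, this algebra contains its predecessor in two ways, since one can forget either the first or the last strand. Thoma's problem for it therefore concerns families that are coherent at both ends. We solve this problem in all affine ADE types. To our knowledge it had not been solved in any of them.

More precisely, fix a Cartan matrix of type $A_\ell^{(1)}$ $(\ell\ge1)$, $D_\ell^{(1)}$ or $E_\ell^{(1)}$, with set of nodes $I=\{0,\dots,\ell\}$. Let $\fn$ be the Lie algebra with generators $e_i$ $(i\in I)$ subject to the Serre relations. Let $U=\bigoplus_nU_n$ be its enveloping algebra, $\bB$ the canonical basis of $U$ at $q=1$, and $\Ld=\sum_ie_i$. A finite-dimensional graded module $M$ over the complex quiver Hecke algebra $R(n)$ of a corresponding quiver \cite{KL, Ro} has a character
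\[
\operatorname{ch}M\in U_n^*,\qquad \operatorname{ch}M(e_{i_1}\cdots e_{i_n})=\dim 1_{i_1\dots i_n}M .
\]
The simple characters form the basis dual to $\bB$ \cite{VV, Ro}. Restriction at either end is dual to multiplication by $\Ld$ on that side. Hence a coherent family of convex combinations of normalized simple characters is the same as the following object.

\begin{dfn}
A \emph{stationary character} is a linear functional $F$ on $U$, non-negative on $\bB$, such that
\begin{equation}\label{stat}
F(1)=1,\qquad F(\Ld y)=F(y\Ld)=F(y)\quad(y\in U).
\end{equation}
\end{dfn}

The numbers $F(e_{i_1}\cdots e_{i_n})$ are then the cylinder probabilities of a stationary random word in $I^\Z$. Our main result is Theorem \ref{main}, which lists the extreme stationary characters. Each node $r\ne0$ gives a random word $F_r$, read off a walk on the $r$-th level zero fundamental module. Choose probabilities $\gm_i$ $(i\in I)$ and $\al_{r,k}$ $(1\le r\le\ell,\ k\ge1)$ of total sum one. At each site of $\Z$, independently, either print the letter $i$, with probability $\gm_i$, or print the next letter of the $k$-th of countably many independent copies of $F_r$, with probability $\al_{r,k}$. These shuffles are exactly the extreme stationary characters.

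The theorem also applies to families that are coherent at one end only, such as those of Ariki--Koike algebras. We show that each extreme family of this kind, in any level, has well defined parameters $\al_{r,k}$. We do not classify the one-sided families that share the same parameters.

The paper is organized in the following way.
\begin{itemize}
\item Section 2 recalls the principal realization of $\fn$ and constructs the characters $F_r$.
\item Section 3 uses only the Serre relations and ergodicity. We regard $F$ as a holomorphic function on a loop group, find its zeros, and obtain the product formula of Theorem \ref{prod}.
\item In Section 4 we combine this formula with the PBW basis of Beck, Chari, Pressley and Nakajima \cite{BCP, BN} and with \eqref{edrei}. This gives the main theorem and its consequences.
\item Section 5 treats type $A$ explicitly. It also shows that in finite type, and for generic Hecke parameter, only independent letters survive.
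\item Appendix A proves a stabilization property of the canonical basis that is needed in Section 4.
\end{itemize}

\section{Loop algebras and elementary characters}

In this section we fix notation and construct the factors out of which all characters will be built. We shall repeatedly use Lusztig's positivity theorem \cite[14.4.13]{Lu}: the product and the coproduct of $U$ have non-negative structure constants in the basis $\bB$. In particular, every word in the $e_i$ is a non-negative combination of elements of $\bB$. Also, the convolution $F*F'=(F\otimes F')\circ\Delta$ of two functionals non-negative on $\bB$ is again non-negative on $\bB$.

\subsection{The principal realization}

The facts below can be found in \cite{Kac, Ko}. Let $\fg$ be the simple Lie algebra of the underlying finite type, $G$ its simply connected group, $a_i$ the Kac labels and $h=\sum_ia_i$ the Coxeter number. We fix a compact form of $G$ and give all finite-dimensional modules invariant Hermitian products $(\cdot\,,\cdot)$. Let $X_i,H_i,X_i^*$ $(1\le i\le\ell)$ be Chevalley generators and $\fb^\pm$ the corresponding Borel subalgebras. Let $X_0$ be a lowest root vector with $[X_0,X_0^*]=-\sum_{i\ge1}a_iH_i$.

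Put $\zeta=e^{2\pi\sqrt{-1}/h}$, and let $\sigma$ be the inner automorphism with $\sigma X_i=\zeta X_i$ for all $i$. The assignment $e_i=\sqrt{a_i}\,zX_i$ identifies
\[
\fn=\{\xi\in z\fg[z]\mid \xi(\zeta z)=\sigma\xi(z)\}=\bigoplus_{k\ge1}\fn_k .
\]
Thus $\fn$ is a Lie algebra over $\C[u]$, where $u=z^h$.

We have $\Ld=z\bL$, where $\bL$ is regular semisimple and commutes with $\bL^*$. Its centralizer $\fh$ is a Cartan subalgebra with mutually orthogonal weight spaces. From now on, weights and roots refer to $\fh$, except that ``highest'' and ``lowest'' refer to $\fb^+$. The $\fh$-valued elements of $\fn$ form the centralizer $\cH$ of $\Ld$, and
\begin{equation}\label{dec}
\fn_k=\cH_k+[\Ld,\fn_{k-1}]\qquad(k\ge2).
\end{equation}
Evaluation at $z_0\ne0$ maps $\fn$ onto $\fg$, with kernel $(u-z_0^h)\fn$, and maps $\cH$ onto $\fh$.

Let $V_1,\dots,V_\ell$ be the fundamental representations. For an extremal weight $\nu$ of $V_r$, with unit weight vector $v_\nu$, the generalized minor $\Delta_\nu(g)=(gv_\nu,v_\nu)$ is an irreducible element of $\C[G]$. Different $\nu$ give different hypersurfaces. The big Gauss cell of a positive system is the set where the minors of its fundamental weights do not vanish \cite{FZ}.

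\begin{dfn}
Let $\nu$ be an extremal weight of $V_r$ and $z\in\C$. We call $(\nu,z)$ a \emph{dominant pair of type $r$} if $\re z\nu(\bL)>\re z\nu'(\bL)$ for every other weight $\nu'$ of $V_r$. We then put
\[
F_{\nu,z}(y)=(y(z)v_\nu,v_\nu),\qquad y\in U.
\]
\end{dfn}

The pairs $(\nu,z)$ and $(\sigma\nu,\zeta z)$ give the same functional, and we identify them. Since $\bL$ has trace zero, a dominant pair satisfies $\re z\nu(\bL)>0$.

\subsection{Walks on level zero fundamental modules}

Let $W_r$ be the specialization at $q=1$ of the $r$-th level zero fundamental module, with its global basis. We need the following properties \cite{K1, K2, CP}.
\begin{itemize}
\item[(W1)] $W_r$ is finite-dimensional. Its composition factors are evaluation modules at a single real point $u=u_r\ne0$. The factor $V_r$ occurs once, and the others have smaller highest weights.
\item[(W2)] For an extremal basis vector $w$, the non-zero vectors $bw$, $b\in\bB$, are the vectors of the global basis.
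\item[(W3)] The crystal of $W_r$ is connected, and $e_i$ applied to a basis vector contains its $\tilde e_i$-neighbour with non-zero coefficient.
\end{itemize}

By (W2) and Lusztig's positivity, every $b\in\bB$ acts on $W_r$ by a non-negative matrix. The matrix of $\Ld$ is irreducible. Indeed, a subset of the crystal that is stable under all $\tilde e_i$ has dominant total weight. At level zero this weight must vanish, so the subset is a union of complete strings, and (W3) applies.

Let $m_r$ be the Perron--Frobenius eigenvalue of $\Ld$, and let $\omega^*,\omega$ be positive left and right eigenvectors with $\langle\omega^*,\omega\rangle=1$. Such eigenvectors are also used to construct central measures in \cite{LT2}. For $\al\ge0$ we define
\begin{equation}\label{Fr}
F_r[\al](y)=(\al/m_r)^k\langle\omega^*,y\omega\rangle\quad(y\in U_k),\qquad F_r=F_r[1].
\end{equation}
Then $F_r$ is a stationary character, and $F_r(e_i)>0$ for all $i$.

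\begin{lem}\label{elem}
The functionals $F_r[\al]$ with $\al>0$ are exactly the $F_{\nu,z}$ with $(\nu,z)$ dominant of type $r$ and $z^h/u_r>0$.
\end{lem}
\begin{prf}
Fix $z$ with $z^h=u_r$. By (W1), the eigenvalues of $\Ld$ on $W_r$ are the numbers $z\nu(\bL)$, where $\nu$ runs over the weights of $W_r$. The eigenvalue $m_r$ is simple and has strictly largest real part. A linear function on the weights attains its maximum at an extremal weight, so $m_r$ comes from a dominant pair $(\nu,z)$ of type $r$.

The matrix coefficient in \eqref{Fr} is the trace of $y$ times a spectral projector of $\Ld$. Traces add over composition factors, hence $F_r[m_r]=F_{\nu,z}$. It remains to rescale $z$, and to note that $z$ and $r$ determine $\nu$.
\end{prf}

\section{A product formula for Serre processes}

We call a functional $F$ on $U$ a \emph{Serre process} if it satisfies \eqref{stat} and is non-negative on words. It defines a shift-invariant probability measure on $I^\Z$, and we say that $F$ is ergodic if this measure is. Here we determine the form of all ergodic Serre processes. The canonical basis enters only in the last assertion of Lemma \ref{mix}.

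\subsection{Ergodicity and the loop group}

Complete the free algebra on the $e_i$ in the norm
\[
\Big\|\sum_wy_ww\Big\|=\sum_n\max_{|w|=n}|y_w|,
\]
and divide by the closed ideal generated by the Serre relations. We obtain a Banach algebra $\cU$ with $\|\Ld\|\le1$. Every Serre process is a functional of norm one on $\cU$.

\begin{lem}\label{mix}
Let $F$ be a Serre process.
\begin{itemize}
\item[(i)] For $y,y'\in U$ there is a complex measure $\mu$ on the unit circle such that
\begin{equation}\label{spec}
F(ye^{s(\Ld-1)}y')=\int e^{s(\lambda-1)}\,d\mu(\lambda).
\end{equation}
\item[(ii)] $F$ is ergodic if and only if, for all $y,y'$,
\begin{equation}\label{mixing}
F(ye^{s(\Ld-1)}y')\longrightarrow F(y)F(y')\qquad(\re s\to+\infty,\ \operatorname{Im}s\text{ fixed}).
\end{equation}
The convergence is then uniform for $y,y'$ in compact subsets of $\cU$, and $F(\eta y)=F(y\eta)=F(\eta)F(y)$ for $\eta\in\cH$.
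\item[(iii)] Almost all ergodic components of $F$ are Serre processes. If $F$ is a stationary character, so are almost all of them.
\end{itemize}
\end{lem}
\begin{prf}
Regard $y$ as a cylinder function of the letters at negative positions, and $y'$ as one of the letters at non-negative positions. Then $F(y\Ld^ny')$ is a matrix coefficient of the $n$-th power of the unitary shift operator. The spectral theorem gives (i).

The limit of \eqref{spec} is $\mu(\{1\})$. This is the expectation of the product of the conditional expectations of $y$ and $y'$ given the invariant events, which proves the equivalence in (ii). Uniformity follows from $\|e^{s(\Ld-1)}\|\le e^{|\operatorname{Im}s|}$ for $\re s\ge0$. For $\eta\in\cH$ we have $F(\eta y)=F(\eta e^{s(\Ld-1)}y)\to F(\eta)F(y)$, and similarly on the right.

For (iii), approximate the indicator of an invariant event $S$ in $L^2$ by non-negative combinations $y'$ of words. The integral of $y$ over $S$ is then a limit of numbers $F(ye^{s(\Ld-1)}y')$ with $s>0$. So it vanishes when $y$ lies in the Serre ideal. If $F$ is a character, it is non-negative when $y\in\bB$. These are countably many conditions on the ergodic components.
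\end{prf}

Since $\fn_k=\sum_i[e_i,\fn_{k-1}]$ and the grading is periodic, there is $C$ with $\|\xi\|\le C^k|\xi(1)|$ for $\xi\in\fn_k$. Fix $\rho>C$. Let $\cN$ be the Banach Lie group of $G$-valued functions $n$ on $|z|\le\rho$, with absolutely convergent Taylor series, such that $n(0)=1$ and $n(\zeta z)=\sigma n(z)$. Its Lie algebra $\hat\fn$ is a completion of $\fn$ and maps continuously to $\cU$.

The group $\cN$ is contracted by $n(z)\mapsto n(tz)$, so this map integrates to a holomorphic homomorphism $\cN\to\cU^\times$. In this way $F$ becomes a holomorphic function on $\cN$, and convolution becomes pointwise multiplication. Elements $\xi\in\hat\fn$ act as left-invariant vector fields, by $(\xi F)(n)=F(n\xi)$. We write $n_1=zn'(0)\in\fn_1$ for the linear term of $n$.

\begin{thm}\label{prod}
For every ergodic Serre process $F$ there is a finite or countable family of dominant pairs $(\nu_j,z_j)$, with $|z_j|=O(1/j)$, such that
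\begin{equation}\label{prodf}
F(n)=e^{F(n_1)}\prod_jF_{\nu_j,z_j}(n)\,e^{-F_{\nu_j,z_j}(n_1)},\qquad n\in\cN .
\end{equation}
The family is determined by the values of $F$ on $\bigoplus_{k\ge2}\cH_k$.
\end{thm}

The proof takes up the rest of the section, in which $F$ is a fixed ergodic Serre process.

\subsection{A differential equation}

The first step says that $\log F$ does not couple different values of $u$. The last part of its proof is the classical argument for Gelfand's theorem on doubly power-bounded operators.

\begin{prp}\label{local}
For $\xi,\eta\in\hat\fn$ we have, wherever $F\ne0$,
\begin{equation}\label{pde}
(u\xi)\,\eta\,\log F=\xi\,(u\eta)\log F .
\end{equation}
\end{prp}
\begin{prf}
For $\xi_1,\dots,\xi_k\in\fn$ consider the cumulant
\[
L_k(\xi_1,\dots,\xi_k)=(\xi_1\cdots\xi_k\log F)(1)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}F(\xi_B).
\]
Here $\pi$ runs over the set partitions of $\{1,\dots,k\}$, and $\xi_B$ is the ordered product. We show by induction on $k$ that $L_k(\xi_1,\dots,u\xi_a,\dots,\xi_k)$ does not depend on the position $a$ of the factor $u$. Then both sides of \eqref{pde} have the same derivatives at $1$, and the proposition follows by analytic continuation.

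Let $k\ge2$, and let $D$ be the difference between the cumulants with $u$ attached to $\xi_a$ and to $\xi_b$. Exchanging two neighbouring arguments changes $L_k$ by a value of $L_{k-1}$ containing their bracket. The bracket is $\C[u]$-bilinear, so by induction $D$ does not depend on the order in which the arguments are written.

Let $f(s)$ be the value of $D$ when $\xi_1$ is replaced by $e^{-s\Ld}\xi_1e^{s\Ld}$. Write this argument first. By \eqref{stat}, each moment containing it has the form $F(\xi e^{s(\Ld-1)}y)$. Hence, by \eqref{spec},
\[
f(s)=\int e^{s(\lambda-1)}d\mu(\lambda)
\]
for some measure $\mu$ on the unit circle. Moreover $f(s)\to0$ as $s\to+\infty$, by \eqref{mixing}, because a cumulant vanishes when one of its arguments factors out of all moments.

Now write the same argument last. The moments become $F(ye^{-s(\Ld-1)}\xi)$, so that also
\[
f(s)=\int e^{-s(\lambda-1)}d\mu'(\lambda).
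\]
The Borel transform of $f$ is therefore holomorphic outside the disc $|w+1|\le1$, and also outside the disc $|w-1|\le1$. These discs meet only at $0$, so $f$ has exponential type zero. The two formulas also show that $f$ is bounded on $\R$. Thus $f$ is constant \cite{Bo}, and $D=f(0)=0$.
\end{prf}

\subsection{The zeros}

Let $Z\subset\cN$ be the zero set of $F$. We use the elementary local theory of analytic hypersurfaces, which holds on Banach manifolds \cite{Ra}. Call a zero \emph{regular} if $F=\varphi^k$ near it, with $d\varphi\ne0$. Regular zeros are dense in $Z$. Indeed, in any open set meeting $Z$, Weierstrass preparation shows that a zero of minimal order is regular.

Let $\cN_{>m}$ be the connected normal subgroup of loops congruent to $1$ modulo $z^{m+1}$.

\begin{lem}\label{origin}
$Z$ contains no coset $n\cN_{>m}$.
\end{lem}
\begin{prf}
Suppose that it does, with $m\ge1$ minimal.

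If $m=1$, then $nn'^{-1}e^{s\Ld}n'e^{-s\Ld}$ lies in the coset for all $n'\in\cN$. By \eqref{mixing}, $F(nn'^{-1})F(n')=0$ for all $n'$. This is impossible, since neither factor vanishes identically.

If $m\ge2$, take $\xi\in\fn_m$ and write $\xi=\eta+[\Ld,\xi']$ as in \eqref{dec}. Modulo $\cN_{>m}$, elements of degree $m$ are central, and
\[
e^{-\xi-\xi'/s}\cdot e^{s\Ld}e^{\xi'/s}e^{-s\Ld}\cdot e^{\eta}\equiv1 .
\]
By Lemma \ref{mix}(ii) it follows that $F(ne^{-\xi-\xi'/s}e^{s(\Ld-1)}e^{\xi'/s})=0$. Letting $s\to+\infty$ we get $F(ne^{-\xi})=0$. The same holds for every element of the coset in place of $n$. Hence $n\cN_{>m-1}\subset Z$, contrary to the choice of $m$.
\end{prf}

\begin{prp}\label{zeros}
Every regular zero of $F$ lies on an irreducible hypersurface $\{F_{\nu,z}=0\}\subset Z$, where $(\nu,z)$ is a dominant pair.
\end{prp}
\begin{prf}
We work near a regular zero, where $F=\varphi^k$.

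\emph{Step 1: $Z$ depends on the value of the loop at one point.} Equation \eqref{pde} reads
\begin{equation}\label{bil}
\varphi\cdot\big((u\xi)\eta\varphi-\xi(u\eta)\varphi\big)=((u\xi)\varphi)(\eta\varphi)-(\xi\varphi)((u\eta)\varphi).
\end{equation}
Fix $\eta$ with $\eta\varphi\ne0$ and put $c=((u\eta)\varphi)/(\eta\varphi)$. By \eqref{bil}, for every $\xi$ there is a holomorphic function $d_\xi$ with
\[
(u\xi)\varphi=c\,\xi\varphi+d_\xi\,\varphi,\qquad (u\xi)\eta\varphi-\xi(u\eta)\varphi=d_\xi\,\eta\varphi .
\]
Using the first relation, we compute on $Z$:
\begin{align*}
\xi(u\eta)\varphi&=(\xi c)(\eta\varphi)+c\,\xi\eta\varphi,\\
(u\xi)\eta\varphi&=\eta(u\xi)\varphi+(u[\xi,\eta])\varphi=(\eta c)(\xi\varphi)+c\,\xi\eta\varphi+d_\xi\,\eta\varphi .
\end{align*}
The second relation now gives $(\xi c)(\eta\varphi)=(\eta c)(\xi\varphi)$ on $Z$. So $dc$ is proportional to $d\varphi$, and $c$ is locally a constant $u_0$ on $Z$.

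Thus the vector fields of the ideal $(u-u_0)\hat\fn$ are tangent to $Z$. This ideal cannot be all of $\hat\fn$, so $|u_0|\le\rho^h$. If $u_0=0$, it is the Lie algebra of $\cN_{>h}$, and analytic continuation contradicts Lemma \ref{origin}. Hence $u_0=z_0^h$ with $z_0\ne0$, and the ideal is dense in the Lie algebra of the kernel of the evaluation
\[
\cN\to G,\qquad n\mapsto n(z_0).
\]
This kernel is connected, because $G$ is simply connected. Therefore, if $n\in Z$ is near our regular zero, $F$ vanishes on all loops with value $n(z_0)$ at $z_0$.

\emph{Step 2: $n(z_0)$ is outside two big cells.} For a root $\beta$ put $x_\beta=z_0\beta(\bL)$, which is non-zero. Define two positive systems $\Phi_\pm$ by declaring $\beta$ positive if $\re x_\beta>0$, or if $\re x_\beta=0$ and $\pm\re(\sqrt{-1}\,x_\beta)>0$.

Suppose that $n(z_0)=AdB$ lies in the big cell of $\Phi_\pm$, with $A$ negative unipotent, $d\in\exp\fh$ and $B$ positive unipotent. Choose $\eta\in\cH$ with $e^{\eta(z_0)}=d$. Choose a holomorphic local section $g\mapsto\hat g$ of the evaluation, on a compact neighbourhood $O$ of $1$, such that $|F(\hat g)|\ge1/2$. For $s=t\pm\sqrt{-1}\,\tau$ put
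\[
A_s=e^{sz_0\bL}Ae^{-sz_0\bL},\qquad B_s=e^{-sz_0\bL}Be^{sz_0\bL}.
\]
If $\tau$ is fixed large enough, then $A_s,B_s\in O$ for all large $t$. The loop $e^{-s\Ld}\hat A_se^{2s\Ld}e^\eta\hat B_se^{-s\Ld}$ has value $n(z_0)$ at $z_0$. By Step 1,
\[
F(\hat A_s\,e^{2s(\Ld-1)}\,e^\eta\hat B_s)=0 .
\]
But by Lemma \ref{mix}(ii) the left hand side is $F(\hat A_s)e^{F(\eta)}F(\hat B_s)+o(1)$ as $t\to+\infty$. This is a contradiction.

\emph{Step 3: identification of the minor.} The evaluation is a submersion with connected fibres, so the equations $\Delta_\nu(n(z_0))=0$ define distinct irreducible hypersurfaces of $\cN$. By Step 2, our smooth piece of $Z$ lies in one of them, and $\nu$ is a fundamental weight of both $\Phi_+$ and $\Phi_-$. By analytic continuation the whole hypersurface lies in $Z$.

Roots with $\re x_\beta=0$ have opposite signs in the two systems, so they are orthogonal to $\nu$. Hence the simple root $\beta$ of $\Phi_+$ dual to $\nu$ has $\re x_\beta>0$. Every other weight of the representation is obtained from $\nu$ by subtracting $\beta$ and further simple roots of $\Phi_+$. Thus $(\nu,z_0)$ is dominant.
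\end{prf}

\subsection{Proof of the product formula}

List the pairs $(\nu_j,z_j)$ of Proposition \ref{zeros}, each as many times as the order of $F$ along its hypersurface, and write $F_j=F_{\nu_j,z_j}$. Every finite product of the $F_j$ divides $F$.

Since $\nu_j(\bL)\ne0$, there is $i$ for which $F_j(e^{te_i})$ is a non-constant polynomial in $tz_j$. Only finitely many polynomials arise in this way, so this one has a zero with $|t|\le C'/|z_j|$. On the other hand $|F(e^{te_i})|\le e^{|t|}$, so this function has $O(R)$ zeros in $|t|\le R$. After reordering, $|z_j|=O(1/j)$.

The $j$-th factor of the product in \eqref{prodf} is $1+O(|z_j|^2)$, locally uniformly on $\cN$. So the product converges. By Proposition \ref{zeros} and the density of regular zeros, it has the same divisor as $F$.

Now restrict to a curve $n(t)=e^{tc_1e_{i_1}}\cdots e^{tc_pe_{i_p}}$. The function $F(n(t))$ is entire of exponential type. The $F_j(n(t))$ are polynomials, so the product in \eqref{prodf} is the canonical product of genus one over its zeros. Hadamard's theorem gives \eqref{prodf} on the curve. Such curves detect the values of a functional on all words, hence \eqref{prodf} holds on $\cN$.

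Finally, taking $n=e^{t\eta}$ gives
\begin{equation}\label{heis}
F(\eta)=\sum_j\nu_j(\eta(z_j)),\qquad \eta\in\cH_k,\ k\ge2 .
\end{equation}
Therefore
\[
\sum_{p\ge0}F(u^p\eta)w^{-p-1}=\sum_j\frac{\nu_j(\eta(z_j))}{w-z_j^h}.
\]
As $\eta$ varies, the residues at $w=z^h$ determine $\sum_{j:\,z_j=z}\nu_j$, where all the pairs over $z^h$ are represented at $z$. The weights that are dominant at $z$ are fundamental weights of one positive system, and so are linearly independent. Their multiplicities are thus determined, and Theorem \ref{prod} is proved.

\begin{rmk}
Characters of quiver Hecke modules satisfy the Serre relations over any field \cite{KL}. Hence Theorem \ref{prod} also applies in positive characteristic. The next section does not.
\end{rmk}

\section{Classification of stationary characters}

We now decide which of the products \eqref{prodf} are non-negative on $\bB$.

\subsection{The main theorem}

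Let $\Omega$ be the set of parameters $(\gm,\al)$ with
\[
\gm_i\ge0\quad(i\in I),\qquad \al_{r,1}\ge\al_{r,2}\ge\dots\ge0\quad(1\le r\le\ell),\qquad \sum_i\gm_i+\sum_{r,k}\al_{r,k}=1 .
\]
Let $\chi_\gm:U\to\R$ be the homomorphism $e_i\mapsto\gm_i$, and define
\begin{equation}\label{Fga}
F_{\gm,\al}=\chi_\gm*\mathop{\ast}_{r,k}F_r[\al_{r,k}] .
\end{equation}
The coproduct of a word is the sum of its splittings into subwords. So \eqref{Fga} is the law of the shuffle described in the introduction.

\begin{thm}\label{main}
The map $(\gm,\al)\mapsto F_{\gm,\al}$ is a bijection from $\Omega$ onto the set of extreme stationary characters. Every stationary character is a mixture of extreme ones in a unique way.
\end{thm}

By Lemma \ref{mix}(iii) and the ergodic decomposition, the extreme characters are the ergodic ones, and the second assertion holds. The first rests on the following proposition.

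\begin{prp}\label{real}
Let $F$ be an ergodic stationary character. If a pair $(\nu_j,z_j)$ in \eqref{prodf} has type $r$, then $z_j^h/u_r>0$.
\end{prp}

\subsection{Passing to lowest weight vectors}

Let $\cF$ be the compact convex set of functionals $\Phi$ that are non-negative on $\bB$ and satisfy $\Phi(1)=1$ and $\Phi(\Ld y)=\Phi(y)$. They all have norm one on $\cU$.

Keep $F$ as in Proposition \ref{real}. Let $r_j$ be the type of $(\nu_j,z_j)$, and put $v_j=v_{\nu_j}$. Consider bounded families $w_j\in V_{r_j}$ with $(w_j,v_j)=1$. We call such a family \emph{admissible} if some $\Phi\in\cF$ satisfies
\begin{equation}\label{adm}
\Phi(n)=e^{\Phi(n_1)}\prod_j\,(n(z_j)w_j,v_j)\,e^{-(n_1(z_j)w_j,v_j)} .
\end{equation}
The family $(v_j)$ is admissible. A uniformly bounded termwise limit of admissible families is admissible, because $\cF$ is compact and $\sum|z_j|^2<\infty$.

\begin{lem}\label{low}
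There is an admissible family in which every $w_j$ is a lowest weight vector.
\end{lem}
\begin{prf}
Let $T_+=\exp\sum_i\R H_i$. Its elements act by positive definite operators. We claim that $tv_j/(tv_j,v_j)$ is admissible for every $t\in T_+$.

Assume this for $t$, with functional $\Phi$, and let $t'$ be close to $t$. For $s>0$, the loop $g=t'e^{s\Ld}t'^{-1}$ is the exponential of a positive combination of the $e_i$. Hence $y\mapsto\Phi(yg)/\Phi(g)$ lies in $\cF$. The vector $g(z_j)tv_j$ is a non-zero multiple of
\begin{equation}\label{step}
t'\big(v_j+K_j(t'^{-1}t-1)v_j\big),\qquad K_j=e^{sz_j(\bL-\nu_j(\bL))}.
\end{equation}
The operator $\bL$ is normal and $(\nu_j,z_j)$ is dominant. So $K_j$ is a contraction, and it tends to the orthogonal projection onto $v_j$ as $s\to\infty$.

If $t'^{-1}t$ is close enough to $1$, the products of the vectors \eqref{step} with $v_j$ are bounded away from zero, uniformly in $j$ and $s$. Replacing $n$ by $ng$ in \eqref{adm} shows that these vectors, once normalized, are admissible. Letting $s\to\infty$ proves the claim for $t'$. The required closeness is uniform on compact subsets of $T_+$, so the claim holds everywhere.

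Next, $v_j$ has a non-zero lowest weight component. This is an argument of Kostant. The line $\C v_j$ is fixed by a Borel subalgebra containing $\fh$, hence containing $\bL^*$. Write this subalgebra as $\Ad(bw)\fb^+$, with $b$ in the Borel subgroup of $\fb^+$ and $w$ in the Weyl group. The element $\Ad(b^{-1})\bL^*$ lies in $\Ad(w)\fb^+$, and it has a non-zero component along each $X_i^*$, $i\ge1$. So $w$ is the longest element, which gives the assertion.

Finally, let $t\to\infty$ along a regular antidominant direction. There are only finitely many different $\nu_j$, so $tv_j/(tv_j,v_j)$ tends boundedly to a lowest weight vector.
\end{prf}

Let $\Phi$ be the functional of this family, and let $\fp=\fn\cap\fb^-[z]$. The algebra $\fp$ is spanned by the elements $H_iu^k$ and by real root vectors, among which only $e_0$ has degree one. It preserves the lines $\C w_j$. Therefore \eqref{adm} gives
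\begin{equation}\label{equi}
\Phi(y\xi)=\Phi(y)\Phi(\xi)\qquad(y\in U,\ \xi\in\fp).
\end{equation}
Moreover, $\Phi$ vanishes on all real root vectors of $\fp$ other than $e_0$, and
\begin{equation}\label{cartan}
\Phi(H_iu^k)=-\sum_{j:\ r_j=i^*}z_j^{hk},
\end{equation}
where $V_{i^*}$ is the dual of $V_i$. We put $\kappa=\Phi(e_0)\ge0$.

\subsection{Reality of the parameters}\label{pbw}

We recall the PBW basis of \cite{BCP} and \cite[\S3]{BN}. Let $\cA=\Z[q,q^{-1}]$. The integral form of the quantized algebra $U_q^+$, with generators $E_i$, has an $\cA$-basis
\[
L(\mathbf c)=L_+(\mathbf c_+)\,S(\mathbf c_0)\,L_-(\mathbf c_-)
\]
with the following properties.
\begin{itemize}
\item[(P1)] $L_\pm$ are ordered monomials in divided powers of the real root vectors whose roots have positive, respectively negative, finite part. At $q=1$ the factors of $L_-$ are divided powers of real root vectors of $\fp$. The rightmost factor of $L_-$ is $E_0^{(m)}$, with $m=m(\mathbf c)\ge0$.
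\item[(P2)] $S(\mathbf c_0)$ is a product, over $1\le i\le\ell$, of arbitrary Jacobi--Trudi determinants in commuting elements $P_{i,k}$. At $q=1$,
\[
\sum_{k\ge0}P_{i,k}t^k=\exp\Big(\epsilon_i\sum_{k\ge1}\frac{(c_it)^k}{k}H_iu^k\Big)
\]
for certain constants $\epsilon_i=\pm1$ and $c_i\in\R\setminus\{0\}$.
\item[(P3)] For indices of the same weight, write $\mathbf c\prec\mathbf c'$ if $\mathbf c_+\le\mathbf c'_+$ and $\mathbf c_-\le\mathbf c'_-$ lexicographically, with at least one strict inequality. The order on $\mathbf c_-$ compares $m$ first. The bar involution is unitriangular for $\prec$. The canonical basis element $b(\mathbf c)$ is the unique bar-invariant element of
\[
L(\mathbf c)+\sum_{\mathbf c'\succ\mathbf c}q^{-1}\Z[q^{-1}]\,L(\mathbf c').
\]
\end{itemize}
Let $\mathbf c+N$ denote the index obtained by increasing $m(\mathbf c)$ by $N$. By (P3), the indices above $\mathbf c+N$ are the $\mathbf c'+N$ with $\mathbf c'\succ\mathbf c$. The next lemma is proved in Appendix A.

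\begin{lem}\label{stab}
At $q=1$, the coefficient of $L(\mathbf c'+N)$ in $b(\mathbf c+N)$ is independent of $N$ for $N$ large.
\end{lem}

\noindent{\it Proof of Proposition \ref{real}:} \
Let $S$ be a Jacobi--Trudi determinant in the $P_{i,k}$, for a fixed $i$, and let $\mathbf c$ be the index with $L(\mathbf c)=S$. We first show that $\Phi(S)\ge0$.

If $\mathbf c'\succ\mathbf c$, then $\mathbf c'_-\ne0$, since the weight is a multiple of the null root. By \eqref{equi}, $\Phi(L(\mathbf c'+N))=0$ unless $L_-(\mathbf c'_-)=e_0^{(m)}$ for some $m\ge1$. In that case it is a fixed multiple of $\kappa^{N+m}/(N+m)!$.

If $\kappa=0$, we obtain $\Phi(S)=\Phi(b(\mathbf c))\ge0$. If $\kappa>0$, Lemma \ref{stab} gives
\[
0\le\frac{N!}{\kappa^N}\,\Phi(b(\mathbf c+N))=\Phi(S)+O(1/N),
\]
and again $\Phi(S)\ge0$.

By \eqref{equi}, $\Phi$ is multiplicative on the $P_{i,k}$. So, by (P2) and \eqref{cartan}, all Jacobi--Trudi determinants of the series
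\[
\sum_k\Phi(P_{i,k})t^k=\prod_{j:\ r_j=i^*}(1-c_iz_j^ht)^{\epsilon_i}
\]
are non-negative. The product converges because $h\ge2$. By \eqref{edrei} its zeros are negative and its poles are positive. Hence $\epsilon_ic_iz_j^h<0$ whenever $r_j=i^*$.

Thus all the numbers $z_j^h$ of type $r$ lie on one real half-line, which does not depend on $F$. To identify it, take $F=F_r$. This character satisfies \eqref{mixing} by the Perron--Frobenius theorem, so it is ergodic. By Lemma \ref{elem} its only pair has $z^h/u_r>0$. \hfill$\Box$\medskip

\noindent{\it Proof of Theorem \ref{main}:} \
Let $F$ be an ergodic character. By Proposition \ref{real} and Lemma \ref{elem}, the factors of \eqref{prodf} are $F_{r_j}[\al_j]$, with $0<\al_j=O(1/j)$.

Fix $i$ and put $p_j(x)=F_{r_j}(e^{xe_i})$. These are finitely many polynomials, with non-negative coefficients, $p_j(0)=1$ and $p_j'(0)>0$. For $t>0$,
\[
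0\le\log F(e^{te_i})=tF(e_i)+\sum_j\big(\log p_j(\al_jt)-\al_jt\,p_j'(0)\big).
\]
The terms with $\al_jt\le1$ are $O(\al_j^2t^2)$, so they sum to $O(t)$. For the other indices $\log p_j(\al_jt)=O(\sqrt{\al_jt})$, and these logarithms also sum to $O(t)$. Dividing by $t$ and letting $t\to\infty$, we find $\sum\al_j<\infty$.

Hence $F$ has the form \eqref{Fga}, with $\gm_i=F(e_i)-\sum_j\al_jp'_j(0)$. By dominated convergence the inequality above reads $0\le\gm_it+o(t)$, so $\gm_i\ge0$. Since $F(\Ld)=1$, we have $(\gm,\al)\in\Omega$.

Conversely, let $(\gm,\al)\in\Omega$. The functional $\chi_\gm$ is a convolution of functionals each supported on the powers of one generator, so it is non-negative on $\bB$. Thus $F_{\gm,\al}$ is non-negative on $\bB$, and it satisfies \eqref{stat} because $\Ld$ is primitive.

The element $e^{s\Ld}$ is group-like. Expanding two words $y,y'$ by the coproduct and applying the Perron--Frobenius theorem in each factor, we get \eqref{mixing} by dominated convergence. So $F_{\gm,\al}$ is ergodic. Finally, it determines $\al$ by Theorem \ref{prod}, and then $\gm$ through its values on the $e_i$. \hfill$\Box$

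\subsection{Large modules and cyclotomic quotients}

Given a non-zero finite-dimensional graded $R(n)$-module $M$, choose a word $w$ of length $n$ with probability $\dim1_wM/\dim M$. Then look at $w$ around a uniformly chosen position. We call the result the local law of $M$.

\begin{cor}
Every limit of local laws, as $n\to\infty$, is a mixture of the $F_{\gm,\al}$. Every $F_{\gm,\al}$ is a limit of local laws of simple modules.
\end{cor}
\begin{prf}
The local law of $M$ on $U_k$ is the average over $a$ of the functionals
\[
y\mapsto\operatorname{ch}M(\Ld^ay\Ld^{n-k-a})/\dim M .
\]
It is non-negative on $\bB$ and satisfies \eqref{stat} up to $O(1/n)$. So every limit is a stationary character.

Conversely, $F=F_{\gm,\al}$ restricted to $U_n$ is the normalized character of a random simple module $D_n$. By the ergodic theorem, the frequencies of subwords of consecutive letters in an $F$-random word of length $n$ converge to $F$ in $L^1$. So do their conditional expectations given $D_n$, which are the local laws of $D_n$.
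\end{prf}

The elements of $\cF$ are the families that are coherent at one end. For a dominant weight $\lambda$, the families for the cyclotomic quotients $R^\lambda(n)$ are those vanishing on $\sum_iUe_i^{\lambda_i+1}$ \cite{KK}. This left ideal is spanned by a part of $\bB$, so they form a face of $\cF$. The next result therefore covers all levels.

\begin{cor}\label{level}
Let $x$ be an extreme point of $\cF$. There are unique non-increasing sequences $\al_{r,k}\ge0$, of total sum at most one, such that
\[
x(\eta)=\sum_{r,k}F_r[\al_{r,k}](\eta)\qquad(\eta\in\cH_p,\ p\ge2).
\]
Every limit point of the functionals $y\mapsto\frac1n\sum_{a<n}x(y\Ld^a)$ is a mixture of characters $F_{\gm,\al}$ with this same $\al$.
\end{cor}
\begin{prf}
We begin as in the ring theorem of Vershik and Kerov. The space $\cH_p$ is spanned by real combinations $\eta$ of words. For large $C$, both $C\Ld^p\pm\eta$ are non-negative combinations of words, and they commute with $\Ld$. So the functionals $y\mapsto x((C\Ld^p\pm\eta)y)$ are non-negative multiples of elements of $\cF$, with sum $2Cx$. Extremality gives $x(\eta y)=x(\eta)x(y)$.

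A limit point $F$ is a stationary character with $F(\eta)=x(\eta)$ and $F(\eta^2)=x(\eta)^2$. Its ergodic components $F'$ satisfy $F'(\eta^2)=F'(\eta)^2$, by Lemma \ref{mix}. Hence the real random variable $F'(\eta)$ has variance zero, and it equals $x(\eta)$ almost surely. Theorem \ref{main}, formula \eqref{heis} and the last assertion of Theorem \ref{prod} complete the proof.
\end{prf}

\section{Examples}

\subsection{The $A_\ell^{(1)}$ case}

Here $h=\ell+1$. Theorem \ref{main} concerns the modules over the affine Hecke algebra of $GL_n$, at a primitive $h$-th root of unity, on which the eigenvalues of the commuting generators are $h$-th roots of unity.

The module $W_r=\bigwedge^r\C^h$ has a basis indexed by the configurations of $r$ particles on $\Z/h$. The generator $e_i$ moves a particle from $i-1$ to $i$ when this is possible. So $F_r$ records the successive jumps in the exclusion walk of maximal entropy. In particular, $F_1$ and $F_{h-1}$ are the two cyclic words with a uniform phase. For $h=2$, every extreme character is a shuffle of independent letters with alternating words $\cdots0101\cdots$.

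For $p\notin h\Z$, let $\eta_p=z^p\bL^p\in\cH_p$, where the power is taken in the vector representation. The identity of Corollary \ref{level}, valid for Ariki--Koike algebras of every level, becomes
\[
x(\eta_p)=\sum_{r=1}^{h-1}\frac{\sin(\pi rp/h)}{\sin(\pi p/h)}\sum_{k\ge1}\Big(\frac{\al_{r,k}}{m_r}\Big)^p,\qquad m_r=\frac{\sin(\pi r/h)}{\sin(\pi/h)},\qquad p\ge2 .
\]

\subsection{Finite type and $A_\infty$}

A stationary character of finite ADE type is an affine one with $F(e_0)=0$. Since $F_r(e_0)>0$, all the $\al_{r,k}$ vanish, and $F$ is a mixture of laws of independent letters.

The same holds in type $A_\infty$, that is, when the Hecke parameter is not a root of unity. In fact positivity on words is enough.

\begin{prp}
A stationary random word with letters in $\Z$ whose probabilities satisfy the Serre relations of type $A_\infty$ is a mixture of words with independent letters.
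\end{prp}
\begin{prf}
As in Lemma \ref{mix}(iii), we may assume that its law $F$ is ergodic. Write the root vectors as matrix units $E_{a,b}$, $a<b$. We have $[\Ld,E_{a,b}]=E_{a-1,b}-E_{a,b+1}$, and $F$ vanishes on this bracket by stationarity. So, for $p\ge2$, the number $F(E_{a,a+p})$ does not depend on $a$. It is also summable in $a$, being bounded by sums of probabilities of words. Hence it is zero.

Reduce the letters modulo $h\ge3$. We obtain an ergodic Serre process of type $A_{h-1}^{(1)}$, whose value on $\eta_p$ is $\sum_aF(E_{a,a+p})=0$ for $p\ge2$. By Theorem \ref{prod} its product \eqref{prodf} is empty, so its letters are independent. Letting $h\to\infty$ concludes the proof.
\end{prf}

\begin{appendices}

\section{Stabilization of the canonical basis}

We prove Lemma \ref{stab}, with the notation of Section \ref{pbw}. Write $E=E_0$, and let $q^*$ stand for an unspecified integer power of $q$.

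The span $A$ of the $L(\mathbf c)$ with $m(\mathbf c)=0$ is the kernel of one of Lusztig's two skew derivations attached to the node $0$ \cite[38.1.6]{Lu}. Call the other one $\partial$. The two derivations commute, so $\partial A\subset A$. The bar involution exchanges their kernels \cite[1.2.14]{Lu}.

Let $a\in A$ be homogeneous and integral, and write $\bar a=\sum_{p\ge0}a_pE^{(p)}$ with integral $a_p\in A$. The Leibniz rule gives
\[
\partial(a_pE^{(p)})=q^*(\partial a_p)E^{(p)}+q^*a_pE^{(p-1)} .
\]
Since $\partial\bar a=0$, it follows that $a_p=\pm q^*\partial^pa_0$.

Identify $U_q^+$ with the Verma module of lowest weight zero. By \cite[3.1.6]{Lu}, the lowering operator of the node $0$ acts on homogeneous elements of $A$ as $\pm q^*\partial/(q-q^{-1})$. Its divided powers preserve the integral form. Hence
\[
a_p=(q-q^{-1})^p\,[p]!\;a_p'
\]
with $a'_p\in A$ integral. Multiplying $\bar a$ by $E^{(M)}$, we obtain
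\begin{equation}\label{bar}
\overline{aE^{(M)}}=\sum_{p\ge0}\ \prod_{k=1}^p\big(q^{M+k}-q^{-M-k}\big)\;a'_p\,E^{(M+p)} .
\end{equation}

Now fix $\mathbf c$ and consider the finite set of indices $\mathbf c'\succeq\mathbf c$. By \eqref{bar}, the matrix of the bar involution on the elements $L(\mathbf c'+N)$ has entries $d_{\mathbf c''\mathbf c'}(q,q^N)$. Here the $d_{\mathbf c''\mathbf c'}(q,x)\in\Z[q^{\pm1},x^{\pm1}]$ do not depend on $N$.

By (P3), the coefficients $f_{\mathbf c'}$ of $b(\mathbf c+N)$ are determined by $f_{\mathbf c}=1$ and
\[
f_{\mathbf c'}-\bar f_{\mathbf c'}=\sum_{\mathbf c\preceq\mathbf c''\prec\mathbf c'}\bar f_{\mathbf c''}\,d_{\mathbf c''\mathbf c'}(q,q^N),\qquad f_{\mathbf c'}\in q^{-1}\Z[q^{-1}] .
\]
We claim that, for large $N$, each $f_{\mathbf c'}$ is a fixed Laurent polynomial in $q$ and $x=q^N$. By induction, the right hand side is such a polynomial, and $f_{\mathbf c'}$ is the sum of its terms with negative exponent of $q$. For large $N$, a monomial $q^ix^j$ has negative exponent exactly when $j<0$, or when $j=0$ and $i<0$. This condition does not involve $N$, which proves the claim. Setting $q=x=1$ proves the lemma.

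\end{appendices}

\end{document}
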